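\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Ultrametricity of all equilibrium states of a lattice spin glass, with applications to aging.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising spin glass on $\Z^d$ with Gaussian pair couplings whose variances are positive
and may decay arbitrarily fast. We show that the Ghirlanda-Guerra identities are not tied to typical
samples from one Gibbs measure: a stronger family of identities holds for every ergodic joining of
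equilibrium states. As a result, any three equilibrium states, no matter how they were selected, have
ultrametric overlaps provided that one of these overlaps reaches the bottom of the support of the
equilibrium overlap distribution. For Glauber dynamics this gives a local form of the dynamic
ultrametricity predicted by Cugliandolo and Kurchan, and an exact relation between two-time
observables and the Parisi order parameter. The results hold in all dimensions and at all positive
temperatures, and the Hamiltonian is not perturbed.
\end{abstract}

\section{Introduction and main results.}

The hierarchical structure of spin glasses predicted by Parisi (see \cite{MPV}) is now understood as a
consequence of the Ghirlanda-Guerra identities \cite{GG}. Panchenko recast these identities as an
invariance under changes of density in \cite{P1} and deduced ultrametricity from this invariance in
\cite{P2}. For mixed even $p$-spin models, the need for a perturbation was recently removed by Aronow and
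Lopatto \cite{AL}. On the lattice, stochastic stability \cite{AC} was established in \cite{AD},
ultrametricity for generically perturbed Hamiltonians in \cite{CMS}, and the equivalence of single
replicas in \cite{NRS}.

These results describe typical samples from one Gibbs measure. A real spin glass is not observed in this
way. After a quench it ages, and the configurations that it visits at different times need not
resemble such samples. Cugliandolo and Kurchan \cite{CK} predicted that their overlaps are
nevertheless ultrametric. Franz, M\'ezard, Parisi and Peliti \cite{FMPP} argued that in finite dimensions
aging is governed by the equilibrium order parameter, and it was proposed in \cite{CCCK} that
relations of this kind hold locally in space. We are not aware of a rigorous version of these predictions
for a lattice model. In this paper we obtain one by showing that ultrametricity is a
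property of the whole set of equilibrium states, and does not depend on how the states are sampled.

Let us fix $d\geq 1$ and numbers $\kappa_v=\kappa_{-v}$, $v\in\Z^d\setminus\{0\}$, such that
\begin{equation}
\kappa_v>0 \ \mbox{ for all } v,\qquad \sum_{v}\sqrt{\kappa_v}<\infty .
\label{kappa}
\end{equation}
The couplings $J=(J_{xy})$, indexed by unordered pairs of distinct sites of $\Z^d$, are independent centered
Gaussian random variables with variances $\kappa_{x-y}$. The inverse temperature is included in $\kappa$.
For example, we may take the Edwards-Anderson model and add to it an arbitrarily weak and rapidly
decaying tail. On the box $\Lambda_L=\{1,\ldots,L\}^d$ of volume $V=L^d$, the Gibbs measure is
$$
G_L(\sigma)=\frac{1}{Z_L(J)}\exp\sum_{\{x,y\}\subset\Lambda_L}J_{xy}\sigma_x\sigma_y,
\qquad \sigma\in\{-1,1\}^{\Lambda_L}.
$$
By an \emph{$n$-state} we will mean a translation invariant law of $(J,\sigma^1,\ldots,\sigma^n)$, with
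$\sigma^l\in\{-1,1\}^{\Z^d}$, such that $J$ has the above distribution and, for all $x$ and $l$, the conditional
law of $\sigma^l_x$ given all other variables is proportional to
$\exp(\sigma_x^l\sum_y J_{xy}\sigma_y^l)$. Thus an $n$-state is a joining of $n$ equilibrium states,
in which the replicas may be correlated at infinity in an arbitrary way. By the ergodic theorem, the overlaps
$$
R_{l,l'}=\lim_{m\to\infty}\frac{1}{m^d}\sum_{x\in\Lambda_m}\sigma_x^l\sigma_x^{l'}
$$
exist almost surely, and they are constant if the state is ergodic.

Given a sequence of laws on boxes $\Lambda_L$ with $L\to\infty$, we call a \emph{bulk limit} any subsequential weak limit of
these laws seen from a uniformly chosen site of $\Lambda_L$. Let $\mu$ be the law of $|R_{1,2}|$ in a bulk
limit of two independent samples from $G_L$. We will see that $\mu$ does not depend on the subsequence. It
is the Parisi order parameter of the model, and we set
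$$
q_*=\min\operatorname{supp}\mu .
$$
For an $n$-state $\lambda$ and $B\subseteq\{1,\ldots,n\}$, let $\lambda_B$ be the marginal of $\lambda$ on $J$
and the replicas in $B$, and let $R_{B,l}=(R_{l',l})_{l'\in B}$. Our first result is the following family of identities.

\begin{theorem}\label{ThGG}
To every ergodic $n$-state $\lambda$, $n\geq1$, one can assign an extension $\lambda^+$ by one more replica
$\sigma^*$ such that $\lambda^+$ is an $(n+1)$-state and the following holds. For every nonempty
$B\subseteq\{1,\ldots,n\}$ and every bounded measurable function $\Psi$ on $[-1,1]^B$ with $\Psi(-r)=\Psi(r)$,
\begin{equation}
n\,\e_{\lambda^+}\Psi(R_{B,*})=\sum_{l\notin B}\Psi(R_{B,l})+|B|\,\e_{(\lambda_B)^+}\Psi(R_{B,*}).
\label{main}
\end{equation}
When $n=1$, the law of $|R_{1,*}|$ under $\lambda^+$ is $\mu$.
\end{theorem}

\noindent
For $B=\{l\}$ the theorem says that $|R_{l,*}|$ has the law
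\begin{equation}
\frac1n\,\mu+\frac1n\sum_{l'\neq l}\delta_{|R_{l,l'}|}.
\label{GG}
\end{equation}
This is the form of the classical Ghirlanda-Guerra identities, except that the first $n$ replicas are now
arbitrary. For larger $B$, equation (\ref{main}) gives the joint law of several overlaps. Our main
result is the following consequence.

\begin{theorem}\label{ThUltra}
In every $3$-state, with probability one,
\begin{equation}
|R_{1,2}|\geq\max\bigl(|R_{1,3}|,|R_{2,3}|,q_*\bigr)\quad\Longrightarrow\quad R_{1,3}=\sgn(R_{1,2})\,R_{2,3}.
\label{ultra}
\end{equation}
In particular, the two smallest of $|R_{1,2}|,|R_{1,3}|,|R_{2,3}|$ are equal, unless all three are less than $q_*$.
\end{theorem}

\noindent
The replica symmetry breaking picture predicts that $q_*=0$, and the droplet picture \cite{FH} predicts that all overlaps
are equal to $\pm q_*$. In either case there are no exceptional triples.

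The use of Theorem \ref{ThUltra} lies in the fact that states are easy to produce. Let $D(\cdot\|\cdot)$ denote the
relative entropy, and let $\sigma(t)$ be the heat-bath Glauber dynamics for $G_L$, in which each
spin is updated at rate one.

\begin{theorem}\label{ThStates}
(a) Let $\rho_L$ be probability measures on $(\{-1,1\}^{\Lambda_L})^n$ that depend measurably on $J$. If
\begin{equation}
\e D(\rho_L\|G_L^{\otimes n})=o(V),
\label{cost}
\end{equation}
then every bulk limit of the joint law of $J$ and a sample from $\rho_L$ is an $n$-state.

(b) Condition (\ref{cost}) holds for the law of $(\sigma(t_1),\ldots,\sigma(t_n))$, for any initial
configuration, whenever $L$, $t_1$ and all the gaps $t_{l+1}-t_l$ tend to infinity. Their relative speeds are arbitrary.
\end{theorem}

\noindent
Condition (\ref{cost}) also holds for independent samples taken with different boundary conditions, even if
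an adversary chooses these conditions after seeing the couplings. It holds as well for Gibbs replicas conditioned on an
event of probability $e^{-o(V)}$. Overlaps that can be reached at such a cost were studied in mean-field models
by Subag \cite{Subag}.

To state the result for the dynamics in finite terms, let
$C_{l,l'}(Q)=|Q|^{-1}\bigl|\sum_{x\in Q}\sigma_x(t_l)\sigma_x(t_{l'})\bigr|$ be the two-time correlation in a cube $Q$.
Given $\eps>0$, call $Q$ \emph{bad} if
$$
\max\bigl(C_{1,2}(Q),C_{2,3}(Q)\bigr)\geq q_*\quad\mbox{and}\quad
C_{1,3}(Q)\leq\min\bigl(C_{1,2}(Q),C_{2,3}(Q)\bigr)-\eps .
$$

\begin{corollary}\label{Cor}
Take any sequence along which $L$, $t_1$, $t_2-t_1$, $t_3-t_2\to\infty$, and pass to a subsequence along which the
bulk limit exists. Let $b_m$ be the limit of the expected fraction of bad cubes among all cubes of side $m$ in $\Lambda_L$.
Then $b_m\to0$ as $m\to\infty$, for every $\eps>0$.
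\end{corollary}

\noindent
Notice that the corollary allows $L\to\infty$ first, so the system never has to reach equilibrium globally.

Our last application ties the dynamics to the statics. In a $2$-state, consider the cross energies
$$
E_v=\lim_{m\to\infty}\frac{1}{m^d}\sum_{x\in\Lambda_m}J_{x,x+v}\,\sigma^1_x\sigma^2_{x+v}.
$$
When the state comes from the dynamics, these are two-time observables.

\begin{theorem}\label{ThEnergy}
In every $2$-state, with probability one,
\begin{equation}
\lim_{k\to\infty}\frac{1}{k^d}\sum_{v\in\Lambda_k}\frac{E_v}{\kappa_v}
=2\sgn(R_{1,2})\int_0^1\min\bigl(s,|R_{1,2}|\bigr)\,\mu([0,s])\,ds .
\label{energy}
\end{equation}
\end{theorem}

\noindent
Thus the local two-time energy and the local two-time correlation always lie on one curve, which is determined by the
equilibrium order parameter. The slope of this curve at $q>0$ is $2\int_q^1\mu([0,s])\,ds$. Up to a constant factor, this is
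the function that \cite{FMPP} predicts for the integrated response.

Let us say what we do not prove. We use that all $\kappa_v$ are positive, so the strictly nearest-neighbor model is
not covered. We do not decide when $\mu$ is nontrivial, and we make no claim about triples whose overlaps are all below $q_*$.
Finally, (\ref{energy}) concerns the two-time energy and not the response function itself.

Several ingredients come from earlier work. The change of density in Theorem \ref{ThRep} below has the form of
Theorem 1 in \cite{P1}. Covariance under local changes of the couplings is the basic property of the metastates of Aizenman and
Wehr \cite{AW}. The idea of duplicating a replica and then comparing barycenters is from \cite{P2}. Lemma
\ref{LemGadget} is a version of the universality of restricted Boltzmann machines \cite{LB}, and the use of the free energy in
Theorem \ref{ThStates} goes back to Holley \cite{Holley}. The new points are that \emph{every} ergodic state has an invariance
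property of this type, and that comparing this property for a state and for its marginals gives (\ref{main}).

\section{Invariance principles.}\label{Sec2}

We begin with some conventions. A function is \emph{local} if it depends on finitely many spins and couplings, and $f_x$
denotes the translate of $f$ by $x$. Configurations on $\Lambda_L$ are extended by zero couplings and by spins equal to $1$.
Couplings are given the topology in which each row $(J_{xy})_y$ converges in $\ell^1$, so that the fields
$\sum_yJ_{xy}\sigma_y$ are continuous. By (\ref{kappa}) and Gaussian concentration, $\sum_y|J_{xy}|$ has all exponential
moments. For a set of pairs $K$ and a summable $u\in\Reals^K$, we write $H_u(\sigma)=\sum_{K}u_{xy}\sigma_x\sigma_y$. For a probability
measure $\Gamma$ and a positive function $z$, we write $\Gamma(z)=\int z\,d\Gamma$ and $d\Gamma^z=z\,d\Gamma/\Gamma(z)$.

Let $\Pi_x^l$ be the operator that averages over $\sigma_x^l$ with the weights
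$\exp(\sigma_x^l\sum_yJ_{xy}\sigma_y^l)$. The Gibbs property in the definition of a state means that
$\e f=\e\,\Pi_x^lf$. Since the weights are positive, it implies the corresponding property for any finite set of spins.
Almost every ergodic component of a state is again a state. Indeed, the invariant $\sigma$-algebra is generated by ergodic averages of
local functions, and these do not change when one spin is flipped. Hence the Gibbs property holds conditionally on this
$\sigma$-algebra. The law of $J$ is the same in almost every component because $J$ is ergodic.

Let $P_L$ be the joint law of the couplings in $\Lambda_L$ and $n$ independent samples from $G_L$. Any state can be
imitated by $P_L$ at a subexponential cost.

\begin{lemma}\label{LemCost}
Let $\lambda$ be an $n$-state and let $A_L$ be events that depend on the couplings and spins in $\Lambda_L$.
If $\lambda(A_L)\to1$ then $\log P_L(A_L)=o(V)$.
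\end{lemma}

\noindent\textbf{Proof.}
Let $S$ be the sum of $|J_{xy}|$ over $x\in\Lambda_L$ and $y\notin\Lambda_L$, so that $\e S=o(V)$. Given $J$ and the spins
outside of $\Lambda_L$, the law under $\lambda$ of the spins inside is at most $e^{2nS}G_L^{\otimes n}$. Therefore,
$\lambda(A_L\cap\{S\leq\eps V\})\leq e^{2n\eps V}P_L(A_L)$, and the left hand side tends to one for every $\eps>0$.
\qed

\begin{lemma}\label{LemOne}
There is exactly one $1$-state, and it is ergodic.
\end{lemma}

\noindent\textbf{Proof.}
Take $n=1$. Any bulk limit of $P_L$ is a $1$-state, so it is enough to show that all ergodic $1$-states coincide.
Let us pass to the variables $\tilde J_{xy}=J_{xy}\sigma_x\sigma_y$. The Gaussian density $p$ of the couplings and the function $Z_L$
are invariant under this gauge transformation, so the density of $(\tilde J,\sigma)$ under $P_L$ is
$$
p(\tilde J)\exp\Bigl(\sum\tilde J_{xy}-\log Z_L(\tilde J)\Bigr).
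$$
This does not depend on $\sigma$, so $\sigma$ is uniform and independent of $\tilde J$. Since $\log Z_L$ is convex, the law of $\tilde J$
has a log-concave density with respect to a Gaussian measure. Such a law satisfies the Gaussian concentration inequality for Lipschitz functions,
with constants that depend only on the largest variance (Chapter 2 in \cite{Ledoux}).

Let $f$ be a bounded local Lipschitz function. The sum $\sum_{x\in\Lambda_L}f_x$ is $O(\sqrt V)$-Lipschitz in $\tilde J$ and,
for fixed $\tilde J$, it has bounded differences in $\sigma$. Hence the $P_L$-probability that $V^{-1}\sum f_x$ deviates from its mean
$m_L$ by more than $\eps$ is exponentially small in $V$. On the other hand, if $\lambda$ is an ergodic $1$-state then, by the ergodic theorem and
Lemma \ref{LemCost}, this average is within $\eps$ of $\lambda(f)$ with $P_L$-probability $e^{-o(V)}$. Therefore,
$\lambda(f)=\lim m_L$, which does not depend on $\lambda$.
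\qed

\medskip
The next result is our invariance principle. It provides a random Gibbs measure $\Gamma$ such that the given replicas respond to local
changes of the couplings as if they had been sampled from $\Gamma$.

\begin{theorem}\label{ThRep}
Every ergodic $n$-state $\lambda$ can be extended to a translation invariant law of $(J,\Gamma,\sigma^1,\ldots,\sigma^n)$
with the following properties.
\begin{itemize}
\item[(i)] $\Gamma$ is an infinite volume Gibbs measure for $J$, and the Gibbs property of the spins $\sigma_x^l$ holds also conditionally on $\Gamma$.
\item[(ii)] Let $K$ be a finite set of pairs and let $J_K=(J_{xy})_{\{x,y\}\in K}$. For any bounded measurable function
$\Phi(\Gamma,\sigma^1,\ldots,\sigma^n)$ and almost all $u\in\Reals^K$,
\begin{equation}
\e\bigl(\Phi\,\big|\,J_K=u\bigr)
=\e\Bigl(\Phi(\Gamma^z,\sigma^1,\ldots,\sigma^n)\,\frac{z(\sigma^1)\cdots z(\sigma^n)}{\Gamma(z)^n}\Bigr),
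\quad\mbox{where } z=\exp H_{u-J_K}.
\label{inv}
\end{equation}
\end{itemize}
\end{theorem}

\noindent
Any extension with these properties will be called a \emph{representation} of $\lambda$.

\medskip\noindent\textbf{Proof.}
We will steer $P_L$ towards $\lambda$ with a penalty that is too weak to be felt locally. Let $(f^k)_{k\geq1}$ be continuous local functions of
$(J,\sigma^1,\ldots,\sigma^n)$, bounded by one, whose expectations determine the law. Let $N_k\geq1$ be the number of sites
involved in $f^k$, and define
$$
\Delta=\sum_{k\geq1}\frac{1}{2^kN_k}\Bigl|\sum_{x\in\Lambda_L}\bigl(f^k_x-\lambda(f^k)\bigr)\Bigr|.
$$
Changing one spin or one coupling changes $\Delta$ by at most $2$. By the ergodic theorem, $\Delta/V\to0$ in probability under $\lambda$.
By Lemma \ref{LemCost}, we can therefore choose $\delta=\delta_L\to0$ with $\delta\leq 1$ and $\delta^2V\to\infty$ such that
$P_L(\Delta\leq\delta^2V)\geq e^{-\delta^2V}$ for large $L$. Let $\tilde P_L$ be the probability measure proportional to $e^{-\delta\Delta}P_L$.
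The normalizing constant is at least $e^{-2\delta^2V}$, so
\begin{equation}
\tilde P_L\leq e^{2\delta^2V}P_L\quad\mbox{ and }\quad\tilde P_L(\Delta\geq3\delta V)\leq e^{-\delta^2V}.
\label{tilt}
\end{equation}
For any $r\geq 0$, the sum of $|J_{xy}|$ over the pairs in $\Lambda_L$ with $|x-y|>r$ is an $O(\sqrt V)$-Lipschitz function of standard Gaussian
variables. By Gaussian concentration and the first inequality in (\ref{tilt}), its mean under $\tilde P_L$ exceeds its mean under $P_L$ by at most $o(V)$.
Together with (\ref{kappa}), this gives tightness of the couplings seen from a uniform site. Let us take a bulk limit of the law of
$(J,G_L,\sigma^1,\ldots,\sigma^n)$ under $\tilde P_L$, and call the second coordinate $\Gamma$.
By the second inequality in (\ref{tilt}), each $f^k$ has the expectation $\lambda(f^k)$ in the limit, so the limit extends $\lambda$.

The measure $G_L$ is a function of $J$ and satisfies the Gibbs equations in $\Lambda_L$. Flipping one spin changes the factor $e^{-\delta\Delta}$ by a factor
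between $e^{-2\delta}$ and $e^{2\delta}$. Since the fields are continuous, (i) follows.

To prove (ii), let $u$ be independent of everything else, with the Gaussian law of $J_K$. Suppose that all pairs in $K$ lie in $\Lambda_L$. Replacing $J_K$ by $u$
turns $G_L$ into $G_L^z$, and it multiplies the Gibbs weight of $(\sigma^1,\ldots,\sigma^n)$ by $\prod_lz(\sigma^l)/G_L(z)^n$.
It changes $e^{-\delta\Delta}$ by a factor between $e^{-2\delta|K|}$ and $e^{2\delta|K|}$. Let $\Phi$ be continuous, and let $\chi,\chi'$ be continuous functions on $\Reals^K$
with compact support. Exchanging the variables of integration $J_K$ and $u$ in the expectation under $\tilde P_L$, averaging over translations and passing to the limit, we get
$$
\e\,\chi(J_K)\chi'(u)\,\Phi(\Gamma,\sigma^1,\ldots,\sigma^n)
=\e\,\chi(u)\chi'(J_K)\,\Phi(\Gamma^z,\sigma^1,\ldots,\sigma^n)\frac{\prod_lz(\sigma^l)}{\Gamma(z)^n}.
$$
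Letting $\chi'\uparrow1$ gives an equality of two measures, which is (\ref{inv}).
\qed

\medskip
The Hamiltonian has only pair interactions, while (\ref{main}) involves all powers of the overlaps. To generate these, we will detach finitely many spins
from the system and use them as hidden variables.

\begin{lemma}\label{LemGadget}
Let $Y$ be a set of $k\geq2$ sites and let $W$ be a disjoint set of $2^{k-1}+k-1$ sites. For couplings $u$ between $W$ and $Y$, consider the function
$\zeta_u=\sum_{\sigma_W}\exp H_u(\sigma)$ on $\{-1,1\}^Y$. Every positive function on $\{-1,1\}^Y$ that is invariant under
$\sigma\to-\sigma$ is a limit of constant multiples of such functions.
\end{lemma}

\noindent\textbf{Proof.}
Denote the spins in $Y$ by $s_1,\ldots,s_k$. Each site of $W$ contributes to $\zeta_u$ a factor $2\cosh h$, where $h$ is a linear function of
$(s_i)$ of our choice. With $h=a(s_1\pm s_i)$ we obtain a constant multiple of $\exp(js_1s_i)$, for any $j\in\Reals$.
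Next, given signs $\eta_2,\ldots,\eta_k$ and $b\in\Reals$, take
$$
h=M\sum_{i\geq2}\eta_is_i+\bigl(b-(k-1)M\bigr)s_1,\quad\mbox{so that}\quad s_1h=b-2M\,\#\{i\geq2:s_1s_i\neq\eta_i\}.
$$
We have $2\cosh h=e^{-s_1h}(1+e^{2s_1h})$. As $M\to\infty$, the second factor tends to $1+e^{2b}$ if $s_1s_i=\eta_i$ for all $i\geq 2$, and to $1$ otherwise.
Let us use one site of $W$ in this way for each of the $2^{k-1}$ patterns $\eta$. The product of the factors $e^{-s_1h}$ has the form
$\mathrm{const}\cdot\exp\sum_{i\geq2}j_is_1s_i$, and we cancel it with the remaining $k-1$ sites. In the limit we can thus assign any value greater than one to each pattern.
\qed

\medskip\noindent\textbf{Proof of Theorem \ref{ThGG}.}
Choose a representation of each ergodic state $\lambda$. Let $\lambda^+$ be obtained by sampling $\sigma^*$ from $\Gamma$, conditionally independently of everything else.
By (i), $\lambda^+$ is a state. The marginal $\lambda_B$ is an ergodic $|B|$-state, and we will compare an arbitrary representation of $\lambda$ with an arbitrary
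representation of $\lambda_B$. Below, we say that a quantity is \emph{consistent} if it takes the same value for both. For $\lambda_B$, it is understood that sums and products run over
$l\in B$ and that $n$ is replaced by $|B|$.

It is enough to prove (\ref{main}) for monomials $\Psi(r)=r_{l_1}\cdots r_{l_k}$ of even degree $k\geq2$, where $l_1,\ldots,l_k\in B$. Indeed, together with the constants, they determine measures on
$[-1,1]^B$ up to the symmetry $r\to-r$. Fix a set $W$ of $2^{k-1}+k-1$ sites, let $\mathcal K$ be the set of all pairs that meet $W$, and let
$$
c(\sigma)=\Bigl(\sum_{\sigma_W}\exp H_{J_{\mathcal K}}(\sigma)\Bigr)^{-1},\qquad
w=\frac{c(\sigma^1)\cdots c(\sigma^n)}{\Gamma(c)^n}.
$$
The function $c$ does not depend on the spins in $W$. All limits below are justified by dominated convergence, because $\sum_{\mathcal K}|J_{xy}|$ has all exponential moments.

\smallskip\noindent\emph{Step 1.}
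Take a set $Y=\{y_1,\ldots,y_k\}$ of $k$ sites outside of $W$, and let $\phi=\sigma^{l_1}_{y_1}\cdots\sigma^{l_k}_{y_k}$. For a finite $K\subset\mathcal K$, the function
$\e(\phi\,|\,J_K=u)$ is determined by $\lambda_B$. The right hand side of (\ref{inv}) with $\Phi=\phi$ is continuous in $u$, and $J_K$ has a positive density by (\ref{kappa}). Therefore,
\begin{equation}
\e\,\phi\,\frac{\prod_lz(\sigma^l)}{\Gamma(z)^n}
\label{cons}
\end{equation}
is consistent for $z=\exp H_{u-J_K}$ and every $u$. Fix $u$ supported on the pairs between $W$ and $Y$ and let $K\uparrow\mathcal K$. We find that (\ref{cons}) is consistent for
$z=\exp(H_u-H_{J_{\mathcal K}})$. Under the Gibbs conditional law of the spins in $W$, the average of this function is $c\,\zeta_u$.
Since $\phi$ does not depend on these spins, by (i) we can replace $z$ by $c\,\zeta_u$ both in the numerator and in the denominator.

The expression (\ref{cons}) does not change if $z$ is multiplied by a constant. Hence, by Lemma \ref{LemGadget}, it is consistent for $z=c\exp(s\sigma_Y)$, where
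$\sigma_Y=\prod_{y\in Y}\sigma_y$ and $s\in\Reals$. Differentiating at $s=0$, we see that
\begin{equation}
\e\,w\,\phi\,\Bigl(\sum_l\sigma^l_Y-n\,\Gamma^c(\sigma_Y)\Bigr)
\label{deriv}
\end{equation}
is consistent.

\smallskip\noindent\emph{Step 2.}
The set $W$, and with it $c$ and $w$, does not depend on $Y$. Let us average (\ref{deriv}) over distinct $y_1,\ldots,y_k\in\Lambda_m\setminus W$ and let $m\to\infty$.
The overlaps of $\sigma^*$ with the other replicas exist for $\Gamma$-almost all $\sigma^*$, and therefore for $\Gamma^c$-almost all $\sigma^*$.
The overlaps among $\sigma^1,\ldots,\sigma^n$ are constant. We conclude that
\begin{equation}
\sum_l\Psi(R_{B,l})\,\e w-n\,\e\,w\,\Gamma^c\bigl(\Psi(R_{B,*})\bigr)
\label{avg}
\end{equation}
is consistent, where $\Gamma^c$ integrates over $\sigma^*$.

\smallskip\noindent\emph{Step 3.}
It remains to remove the weights. The random variable $\Phi=\Gamma(\Psi(R_{B,*}))$ is translation invariant. Since $J$ is ergodic, $\e(\Phi\,|\,J)$ is constant, so the left hand side of (\ref{inv}) equals $\e\Phi$.
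By continuity, the right hand side equals $\e\Phi$ also for $u=0$. Let $K\uparrow\mathcal K$. Overlaps do not depend on the spins in $W$, so we can integrate these spins out as in Step 1. This gives
$$
\e\,w\,\Gamma^c\bigl(\Psi(R_{B,*})\bigr)=\e_{\lambda^+}\Psi(R_{B,*}).
$$
The same argument with $\Phi=1$ gives $\e w=1$. The consistency of (\ref{avg}) now reads
$$
\sum_{l\leq n}\Psi(R_{B,l})-n\,\e_{\lambda^+}\Psi(R_{B,*})=\sum_{l\in B}\Psi(R_{B,l})-|B|\,\e_{(\lambda_B)^+}\Psi(R_{B,*}),
$$
and this is (\ref{main}).

Finally, take $n=1$ and $B=\{1\}$. We have just shown that all representations of the unique $1$-state give the same law of $|R_{1,*}|$.
The proof of (i) and (ii), with $\delta=0$, shows that any bulk limit of $(J,G_L,\sigma^1)$ under $P_L$ is such a representation. Therefore, $\mu$ does not depend on the subsequence, and it is equal to this law.
\qed

\section{Applications.}\label{Sec3}

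We first show that a replica can always be duplicated. Notice that replacing one replica $\sigma^l$ by $-\sigma^l$ turns an ergodic state into an ergodic state.

\begin{lemma}\label{LemDup}
Let $(a_{l,l'})$ be the overlap matrix of an ergodic $n$-state with $n\geq2$. Suppose that $b>q_*$ and $b>|a_{l,n}|$ for all $l<n$.
Then there is an ergodic $(n+1)$-state in which
$$
R_{l,l'}=a_{l,l'}\ \mbox{ for } l,l'\leq n,\qquad R_{l,n+1}=a_{l,n}\ \mbox{ for } l<n,\qquad|R_{n,n+1}|<b.
$$
\end{lemma}

\noindent\textbf{Proof.}
Let $\lambda$ be the given state. Apply (\ref{main}) with $B=\{1,\ldots,n-1\}$ and with $\Psi$ the indicator of the set $\{\pm R_{B,n}\}$. Dropping the last term, we get
$$
\lambda^+\bigl(R_{B,*}=\pm R_{B,n}\bigr)\geq\frac1n .
$$
On the other hand, (\ref{GG}) and our assumptions on $b$ give
$$
\lambda^+\bigl(|R_{n,*}|\geq b\bigr)=\frac1n\,\mu([b,\infty))<\frac1n .
$$
Therefore, with positive probability, $R_{B,*}=\pm R_{B,n}$ and $|R_{n,*}|<b$. This event is translation invariant, so it has probability one under some ergodic component of $\lambda^+$
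that is a state and gives the first $n$ replicas the overlaps $(a_{l,l'})$. It remains to change the sign of $\sigma^*$ if necessary.
\qed

\medskip\noindent\textbf{Proof of Theorem \ref{ThUltra}.}
We may assume that the state is ergodic and, after changing the sign of $\sigma^2$, that $q=R_{1,2}\geq0$. Suppose that $q\geq\max(|R_{1,3}|,|R_{2,3}|,q_*)$, and fix $b>q$ and $m\geq1$.
Let us apply Lemma \ref{LemDup} $m-1$ times to the first replica and then $m-1$ times to the second one. At each step all overlaps between different replicas remain less than $b$ in absolute value, so the lemma applies again.

The final overlap matrix is positive semi-definite, being a limit of Gram matrices. It is therefore the Gram matrix of unit vectors $\xi_1,\ldots,\xi_m,\eta_1,\ldots,\eta_m,\theta$ such that
$$
\xi_i\cdot\eta_j=q,\qquad\xi_i\cdot\theta=R_{1,3},\qquad\eta_j\cdot\theta=R_{2,3}
$$
for all $i,j$, while $\xi_i\cdot\xi_j<b$ and $\eta_i\cdot\eta_j<b$ for $i\neq j$. The barycenters $\bar\xi$ and $\bar\eta$ have squared norms at most $b+1/m$, and $\bar\xi\cdot\bar\eta=q$. Hence
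$$
(R_{1,3}-R_{2,3})^2\leq\|\bar\xi-\bar\eta\|^2\leq2(b-q)+\frac2m .
$$
Letting $m\to\infty$ and $b\downarrow q$ finishes the proof.
\qed

\medskip\noindent\textbf{Proof of Theorem \ref{ThEnergy}.}
Both sides of (\ref{energy}) change sign with $\sigma^2$, so we may assume that the state $\lambda$ is ergodic and that $q=R_{1,2}\geq0$. Let us apply (\ref{inv}) to the single pair $\{0,v\}$ and to
$\phi=\sigma^1_0\sigma^2_v$, and call the right hand side $I(u)$. Differentiating in $u$ and using (\ref{inv}) once more, we see that $I'(u)$ is the conditional expectation of
$\phi\,(\sigma_0^1\sigma_v^1+\sigma_0^2\sigma_v^2-2\Gamma(\sigma_0\sigma_v))$ given $J_{0v}=u$. By the ergodic theorem and Gaussian integration by parts,
$$
E_v=\e J_{0v}I(J_{0v})=\kappa_v\,\e I'(J_{0v})=\kappa_v\bigl(2q-2\,\e_{\lambda^+}\sigma_0^1\sigma_0^*\sigma_v^2\sigma_v^*\bigr).
$$
Let us average over $v\in\Lambda_k$ and let $k\to\infty$. Since $R_{2,*}$ is translation invariant, the left hand side of (\ref{energy}) equals $2q-2\,\e_{\lambda^+}R_{1,*}R_{2,*}$.

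By (\ref{GG}), both $U=|R_{1,*}|$ and $U'=|R_{2,*}|$ have the law $(\mu+\delta_q)/2$. We claim that $\max(q,U,U')\geq q_*$ almost surely. This is clear if $q\geq q_*$.
If $q<q_*$, then each of the events $\{U\geq q_*\}$ and $\{U'\geq q_*\}$ has probability $1/2$. They are disjoint by Theorem \ref{ThUltra}, so one of them must occur.

We can therefore apply (\ref{ultra}) to the largest of the three overlaps. It shows that $R_{1,*}R_{2,*}$ equals $qU$ if $U>q$ (and then $U'=q$), equals $qU'$ if $U'>q$ (and then $U=q$), and equals $U^2$ otherwise. In all cases,
$$
R_{1,*}R_{2,*}=\min(U,q)^2+q(U-q)_++q(U'-q)_+ .
$$
Taking expectations, we get $2\,\e_{\lambda^+}R_{1,*}R_{2,*}=q^2+\int g\,d\mu$, where
$$
g(u)=\min(u,q)^2+2q(u-q)_+=2\int_0^u\min(s,q)\,ds .
$$
Since $g(1)=2q-q^2$, the left hand side of (\ref{energy}) is $\int(g(1)-g)\,d\mu$. By Fubini's theorem, this equals the right hand side.
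\qed

\medskip\noindent\textbf{Proof of Theorem \ref{ThStates}.}
(a) Let $f$ be a continuous local function with $|f|\leq1$, and fix $l\leq n$. We need to show that $f-\Pi_0^lf$ has mean zero in the limit.
Take $k$ larger than the diameter of the set formed by the origin and the sites involved in $f$. Let $U$ be the intersection of $\Lambda_L$ with a coset of $k\Z^d$, and let $S_U$ be the sum of $|J_{xy}|$ over the pairs in $U$. Then
$$
\e S_U\leq\eps_k|U|,\quad\mbox{where }\ \eps_k=\sum_{|v|\geq k}\sqrt{\kappa_v}.
$$
Let $G'$ and $\Pi'_x$ be defined as $G_L^{\otimes n}$ and $\Pi_x^l$, but without the couplings inside $U$. We have
$$
D(\rho_L\|G')\leq D(\rho_L\|G_L^{\otimes n})+2nS_U,\qquad\sum_{x\in U}|\Pi_x^lf_x-\Pi_x'f_x|\leq2S_U.
$$
Under $G'$, given all spins except $(\sigma^l_x)_{x\in U}$, the variables $f_x-\Pi_x'f_x$ for $x\in U$ are independent and centered, and each takes values in an interval of length $2$.
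By Hoeffding's lemma and the entropy inequality,
$$
\Bigl|\rho_L\Bigl(\sum_{x\in U}(f_x-\Pi_x'f_x)\Bigr)\Bigr|\leq\sqrt{2|U|\,D(\rho_L\|G')}.
$$
Let us take expectations, sum over the $k^d$ cosets, divide by $V$ and let $L\to\infty$. By (\ref{cost}), the mean of $f-\Pi_0^lf$ in the limit is at most $2\sqrt{n\eps_k}+2\eps_k$ in absolute value. Now let $k\to\infty$.

\smallskip
(b) Let $p_t(\eta,\cdot)$ be the transition kernel of the dynamics. By the Markov property, the chain rule and the convexity of the relative entropy, it is enough to show that
\begin{equation}
\e\max_\eta D\bigl(p_t(\eta,\cdot)\,\|\,G_L\bigr)=o(V)\quad\mbox{as } L,t\to\infty.
\label{relax}
\end{equation}
Partition $\Lambda_L$ into its intersections $Q$ with the cubes of a grid of side $k$. Let $S$ be the sum of $|J_{xy}|$ over the pairs in $\Lambda_L$ that join different blocks, and let $h_Q$ be the sum over the pairs that meet $Q$.
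For a probability measure $\rho$, let
$$
D_Q=\int D\bigl(\rho(\cdot\,|\,\sigma_{Q^c})\,\|\,G_L(\cdot\,|\,\sigma_{Q^c})\bigr)\,d\rho(\sigma).
$$
If $G_L$ is replaced by the product of the free Gibbs measures of the blocks, then $D(\rho\|G_L)\leq\sum_QD_Q$ by the tensorization of entropy. This replacement changes the left hand side by at most $2S$ and the right hand side by at most $4S$. Therefore,
$$
D(\rho\|G_L)\leq6S+\sum_QD_Q .
$$
We always have $D_Q\leq k^d\log2+2h_Q$. If $h_Q\leq M$, then $G_L(\cdot\,|\,\sigma_{Q^c})$ has a density between $e^{-2M}$ and $e^{2M}$ with respect to the uniform measure. It then satisfies a logarithmic Sobolev inequality with a constant $C=C(M)$, by the inequality on the discrete cube and the
bounded perturbation lemma of \cite{HS}. This means that $D_Q\leq C\sum_{x\in Q}G_L(\Var_x\sqrt F)$, where $F=d\rho/dG_L$ and $\Var_x$ is the conditional variance in $\sigma_x$.

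Along the dynamics, $\varphi(t)=D(p_t(\eta,\cdot)\|G_L)$ satisfies $-\varphi'\geq\sum_xG_L(\Var_x\sqrt F)$. Hence $\varphi\leq X-C\varphi'$, where
$$
X=6S+\sum_Q(k^d\log2+2h_Q)\,I(h_Q>M)
$$
does not depend on $\eta$. Integrating this inequality gives
$$
\varphi(t)\leq X+e^{-t/C}\Bigl(V\log2+2\sum_{\{x,y\}\subset\Lambda_L}|J_{xy}|\Bigr).
$$
By (\ref{kappa}), $\limsup_L\e X/V$ can be made arbitrarily small by choosing first $k$ and then $M$ large. This proves (\ref{relax}).
\qed

\medskip\noindent\textbf{Proof of Corollary \ref{Cor}.}
By Theorem \ref{ThStates}, the bulk limit is a $3$-state, and $b_m$ is the probability in this state that $\Lambda_m$ is bad. As $m\to\infty$, the correlations $C_{l,l'}(\Lambda_m)$ converge almost surely to $|R_{l,l'}|$.
The two inequalities that define a bad cube describe a closed set. By Theorem \ref{ThUltra}, the limit belongs to this set with probability zero.
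\qed

\end{document}
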